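# Unconditional energy quantization and min–max for Willmore surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the energy identity for closed Willmore surfaces of any fixed topology, in any codimension, with no hypothesis on conformal classes, residues or Morse indices. The ambient space is Euclidean space or a closed Riemannian manifold. In the latter case we assume an area bound, and we show that this bound is automatic for generic metrics. We then extend Willmore min–max theory from spheres in $\mathbb R^n$ to all closed surfaces and to Riemannian targets. We also bound the Morse index of a Willmore surface in terms of its energy and topology.

## 1. Introduction

Let $\Sigma$ be a closed connected surface, orientable or not. Let $(M^n,h)$, $n\ge3$, be a closed Riemannian manifold or $\mathbb R^n$. For an immersion $f:\Sigma\to M$ with second fundamental form $A$ and mean curvature $H=\frac12\operatorname{tr}A$, put
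$$W_\kappa(f)=\int_\Sigma\big(|H|^2+\kappa(f_*T\Sigma)\big)\,d\mu .$$
Here $\kappa$ is a smooth function on the tangent 2-planes of $M$. Taking the sectional curvature, $\kappa=\sec$, gives the conformally invariant Willmore energy. In $\mathbb R^n$ we always take $\kappa=0$ and write $W$. Critical points are called Willmore immersions.

### Previous results

Bernard and Rivière [BR] proved that Willmore surfaces in $\mathbb R^n$ with bounded energy lose no energy in necks, provided their conformal classes stay in a compact set. Michelat and Mondino [MM] treated Riemannian targets. They cover spheres of bounded area, and higher genus when the conformal classes are bounded and a weak limit is assumed.

For degenerating conformal classes, the known results are conditional:

- Laurain and Rivière [LR] assume that a residue on each collar decays fast enough.
- Martino [Ma] assumes bounded Morse index, in $\mathbb R^3$.
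- Li, Yin and Zhou [LYZ] compute the lost energy exactly in terms of the residue, and give non-closed model examples.

Rivière [Ri] built a min–max theory for spheres in $\mathbb R^n$. His Open Problem 3 asks for its extension to general surfaces, and names the missing energy identity as the obstruction. The extension to Riemannian targets is the stated motivation of [MM].

Upper semicontinuity of index plus nullity is known under hypotheses on the residues and the limit [MR, Mi]. Lan, Martino and Rivière [LMR, Open Question II.5] ask whether the index can be estimated by the topology and the energy.

### New results

A *punctured Willmore surface* in $Y=M$ or $\mathbb R^n$ is a proper smooth Willmore immersion $\omega:S\to Y\setminus Z$ with $\int|A|^2<\infty$. Here $Z$ is finite, and $S$ is conformally a closed surface minus finitely many points, possibly disconnected or empty. We require that $\omega$ extend across each puncture as a possibly branched $W^{2,2}$ conformal immersion. At an end in $\mathbb R^n$, this is required after an inversion.

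We say that $f_k:\Sigma\to M$ *bubble converges* to punctured Willmore surfaces $\omega_0$ in $M$ and $\omega_1,\dots,\omega_J$ in $\mathbb R^n$ if the following hold.

**(a)** We have $f_k\to\omega_0$ smoothly over $M\setminus Z_0$. For $j\ge1$ there are points $p_{jk}$ and radii $r_{jk}\to0$ such that $r_{jk}^{-1}\exp_{p_{jk}}^{-1}\circ f_k\to\omega_j$ smoothly over $\mathbb R^n\setminus Z_j$.

**(b)** Remove small discs about the punctures. For large $k$, the corresponding regions of $\Sigma$ are disjoint. Their complement consists of annuli, the *necks*, which join the punctures in pairs.

**(c)** We have $\operatorname{Area}(f_k)\to\operatorname{Area}(\omega_0)$, and
$$\int|A_{f_k}|^2\to\sum_{j=0}^J\int|A_{\omega_j}|^2,\qquad W_\kappa(f_k)\to W_\kappa(\omega_0)+\sum_{j=1}^JW(\omega_j).$$

For $j\geq1$ one has $W(\omega_j)=W(\hat\omega_j)-4\pi\theta_j$, where $\hat\omega_j$ is the closed inverted surface and $\theta_j$ counts the ends with multiplicity. So (c) is the energy identity in its usual form.

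In the following three settings we need no area hypothesis.

- **(E)** $M=\mathbb R^n$. Immersions are taken up to translation and dilation.
- **(P)** $M$ is closed and $\kappa>0$.
- **(G)** $M$ is closed, $\kappa=\sec$, and $M$ contains no totally umbilic 2-disc. This holds for a residual set of metrics on every closed manifold (Section 6).

**Theorem A (energy identity).** *Let $f_k:\Sigma\to M$ be Willmore immersions with bounded energy. Assume (E), (P) or (G), or else that $M$ is closed and the areas are bounded. Then a subsequence bubble converges. Moreover, the oscillation of the tangent plane on each neck tends to zero when $k\to\infty$ and then the discs in (b) shrink.*

For the next theorem, let $X$ be a compact metric space and $X_0\subset X$ a closed, possibly empty, subset. Let $\Phi_0:X\to\operatorname{Imm}(\Sigma,M)$ be continuous in the smooth topology, and let $\mathcal F$ be its homotopy class relative to $X_0$.

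**Theorem B (min–max).** *Assume (E), (P) or (G), and suppose that*
$$\beta:=\inf_{\Phi\in\mathcal F}\max_X W_\kappa\circ\Phi>\sup_{X_0}W_\kappa\circ\Phi_0 .$$
*Then some sequence of immersions, each regularly homotopic to a member of $\Phi_0(X)$, bubble converges to punctured Willmore surfaces with*
$$\beta=W_\kappa(\omega_0)+\sum_{j=1}^JW(\omega_j).$$
*If no member of $\Phi_0(X)$ is null-homotopic, then $\omega_0$ is nonempty.*

**Theorem C (index).** *Assume (E), (P) or (G). Every Willmore immersion $f:\Sigma\to M$ with $W_\kappa(f)\le\Lambda$ satisfies*
$$\operatorname{Index}(f)+\operatorname{Nullity}(f)\le C(M,h,\kappa,\Sigma,\Lambda).$$
*The same holds for every closed $M$ and every $\kappa$ if also $\operatorname{Area}(f)\le\Lambda$.*

Index and nullity refer to normal variations. Theorem B solves Rivière's problem, formulated for homotopy classes of families. Theorem C gives the upper bound asked for in [LMR], with a non-explicit constant. As in [LR, Ri], the limits are only asserted to solve the Willmore equation away from the punctures. Our bubbles are ambient blow-ups, so they may have positive genus.

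### The idea

Earlier work studies one collar of the domain at a time. As shown in [LYZ], energy can be lost on a collar through a slow rotation of the tangent plane. This rotation is modelled by the biharmonic function $By\log|y|$, where $B$ is a matrix.

We instead study all the sheets crossing one *ambient* annulus together. They bound the part of the closed surface that lies inside the annulus, so their fluxes under dilation add up to almost zero. But an $m$-fold rotating sheet has flux $\pi m|B|^2$ to leading order. These fluxes all have the same sign, so none of the sheets can rotate.

## 2. The regularized problem

Unless stated otherwise, $M$ is closed, isometrically embedded in $\mathbb R^N$, and scaled so that its injectivity radius exceeds $10$. For $\sigma\ge0$ and $\lambda\in[0,1]$, put
$$E(f)=W_{\kappa+\lambda}(f)+\eta(f),\qquad \eta(f)=\sigma^2\int_\Sigma\big(|\nabla A|^2+|A|^4\big)\,d\mu .$$
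A smooth critical immersion of $E$ is called *$(\sigma,\lambda)$-critical*, or just *critical*. Theorems A and B will follow from one statement.

**Theorem D.** *Let $f_k:\Sigma\to M$ be $(\sigma_k,\lambda_k)$-critical, with bounded area and bounded $W_\kappa$. Suppose that $\sigma_k,\lambda_k\to0$ and*
$$\eta(f_k)\log(1/\sigma_k)\to0,\tag{1}$$
*where the left side means $0$ if $\sigma_k=0$. Then a subsequence bubble converges.*

The Gauss equation reads $K=\sec+|H|^2-\frac12|A^\circ|^2$, where $A^\circ$ is the trace-free part of $A$. By Gauss–Bonnet, bounds on area and energy therefore give a bound
$$\operatorname{Area}(f)+\int_\Sigma|A|^2\,d\mu\le\Lambda .\tag{2}$$

Besides linear elliptic theory, we use four standard facts.

**(F1) Monotonicity** [Si]. A closed connected surface in $\mathbb R^N$ satisfies $\operatorname{diam}^2\le C\operatorname{Area}\cdot W$ and
$$r^{-2}\mu\{|f-p|<r\}+\int\frac{|(f-p)^\perp|^2}{|f-p|^4}\,d\mu\le CW(f).$$
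For $p\in M$, put $\rho=d_M(p,f)$. The radial unit vector is $\partial_\rho=(f-p)/|f-p|+O(\rho)$. So (2) implies
$$\mu\{\rho\le r\}\le\pi m_*r^2,\qquad\int_{\{\rho<4\}}\rho^{-2}|\partial_\rho^\perp|^2\,d\mu\le C,\tag{3}$$
where the integer $m_*\geq1$ and $C$ depend only on $M$ and $\Lambda$.

**(F2) Smooth compactness** [Lan, Br]. Consider proper immersions into an open set $U$, with locally uniform bounds on the area and on every $|\nabla^jA|$. A subsequence converges *smoothly over $U$* to a proper immersion $\omega$. This means that for each compact $U'\subset U$ there are embeddings $\psi_k$ of a neighbourhood of $\omega^{-1}(U')$, whose images contain $f_k^{-1}(U')$, such that $f_k\circ\psi_k\to\omega$ smoothly.

**(F3) $C^1$ compactness** [Lan, Br]. Consider immersions of $\Sigma$ into a bounded subset of $\mathbb R^N$, with bounded area and bounded $\int|A|^4$. After reparametrization, a subsequence converges in $C^1$ to an immersion.

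**(F4) Punctures** [KL, Theorem 3.1]. A smooth conformal immersion of a punctured disc into $\mathbb R^N$, with finite area and finite $\int|A|^2$, extends as a possibly branched $W^{2,2}$ conformal immersion.

To view $f$ *at scale $s$ about $p$* means to use normal coordinates at $p$ divided by $s$. The rescaled immersion is critical for the metric, potential and parameter
$$h(sx),\qquad s^2(\kappa+\lambda)(sx,\cdot),\qquad \sigma/s .\tag{4}$$
The first two differ from the Euclidean metric $h_0$ and from $0$ by $O(s^2)$ in every $C^j_{\rm loc}$. The quantities $\int|A|^2$ and $\eta$ are unchanged.

## 3. Regularity uniform in $\sigma$

**Lemma 1.** *Let $l\ge6$ and $0<\varepsilon_k\le1$. Let $u_k:D\to\mathbb R^{n-2}$ be smooth maps on a disc whose graphs are critical for metrics $h_k$, potentials $\kappa_k$ and arbitrary $\sigma_k\ge0$. Suppose that $\|u_k\|_{C^l}=O(\varepsilon_k)$, and that $h_k-h_0$ and $\kappa_k$ are $o(\varepsilon_k)$ in every $C^j_{\rm loc}$.*

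*Then a subsequence of $u_k/\varepsilon_k$ converges in $C^l_{\rm loc}(D)$. If $\varepsilon_k,\sigma_k\to0$, the limit is biharmonic.*

*Proof.* Drop the index $k$. Put $L=g^{ij}\partial_i\partial_j$, where $g$ is the induced metric.

The gradient of $\int|H|^2$ is $\frac12(0,L^2u)^\perp$ plus terms of order at most three. The gradient of $\int|\nabla A|^2$ is $-2(0,L^3u)^\perp$ plus terms of order at most five. The map $\xi\mapsto(0,\xi)^\perp$ is an isomorphism onto the normal space. So the Euler–Lagrange equation has the form
$$L^2u-4\sigma^2L^3u=F+\sigma^2G .\tag{5}$$
Here $F$ and $G$ are smooth functions of the jets of $h$ and $\kappa$, and of the 3-jet and the 5-jet of $u$, respectively. They do not depend on $\sigma$, and they vanish when $(u,h,\kappa)=(0,h_0,0)$. Hence $\|F\|_{C^{l-3}}+\|G\|_{C^{l-5}}\le C\varepsilon$.

Put $v=L^2u-F$, so that $\|v\|_{C^{l-4}}\le C\varepsilon$. If $\sigma=0$, then $v=0$. Otherwise, with $c=1/(4\sigma^2)$,
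$$(c-L)v=\tfrac14G+LF,$$
and the right side is $O(\varepsilon)$ in $C^{l-5}$.

Let $\zeta$ be a cutoff function and $|\alpha|\le l-5$. Commuting $\zeta\partial^\alpha$ with $L$ produces at most $l-4$ derivatives of $v$. Thus $|(c-L)(\zeta\partial^\alpha v)|\le C\varepsilon$. The maximum principle, applied to each component, gives $c|\zeta\partial^\alpha v|\le C\varepsilon$. So $Lv$ is $O(\varepsilon)$ in $C^{l-5}_{\rm loc}$, uniformly in $\sigma$.

Interior Schauder estimates now bound $v$ in $C^{l-4,1/2}_{\rm loc}$ by $C\varepsilon$. Applying them twice more to $L^2u=v+F$ bounds $u$ in $C^{l,1/2}_{\rm loc}$ by $C\varepsilon$. This gives the convergence.

The Euclidean Willmore equation linearizes to $\Delta^2u=0$ at a plane. So $F=o(\varepsilon)$ when $\varepsilon\to0$, and the last claim follows from (5). ∎

**Lemma 2 ($\varepsilon$-regularity).** *There are $\varepsilon_0>0$ and constants $C_j$, depending only on $(M,h,\kappa)$, with the following property. Suppose that $f$ is critical, $r\le1$, and $\int_{B^\Sigma(y,r)}|A|^2\le\varepsilon_0$ on an intrinsic ball. Then $|\nabla^jA|(y)\le C_jr^{-j-1}$ for all $j$.*

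*Proof.* Fix $l\ge4$ and put $\Theta=\sum_{j\le l}|\nabla^jA|^{1/(j+1)}$. We first bound $r\Theta(y)$ under a threshold $\varepsilon^{(l)}$ that may depend on $l$.

If this is impossible, there are examples with $\int_{B^\Sigma(y_k,r_k)}|A|^2\to0$ and $r_k\Theta(y_k)\ge k$. Let $z_k$ maximize $(r_k-d(y_k,\cdot))\Theta$ on the closed ball. Then $\Theta\le2\Theta(z_k)$ on the ball of radius $k/(2\Theta(z_k))$ about $z_k$.

View $f_k$ at scale $1/\Theta(z_k)\to0$ about $f_k(z_k)$. Near $z_k$ the surface is a graph over a fixed disc of its tangent plane, bounded in $C^{l+2}$. By Lemma 1 with $\varepsilon_k=1$, a subsequence converges in $C^{l+2}_{\rm loc}$. The limit has $A=0$, but $\Theta=1$ at the origin. This is a contradiction.

Take $\varepsilon_0=\varepsilon^{(4)}$. Then $|A|\le C/r$ on $B^\Sigma(y,r/2)$, so $\int_{B^\Sigma(y,\theta r)}|A|^2\le C\theta^2$ for small $\theta$. Choosing $\theta$ with $C\theta^2\le\varepsilon^{(l)}$ gives the estimate for every $l$. ∎

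## 4. The neck estimate

In this section $f$ is critical and satisfies (2), and $\sigma\le1$. Fix $p\in M$ and use normal coordinates at $p$. Define
$$e(s)=\max_{\{\rho=s\}}\Big(|\partial_\rho^\perp|+\sum_{j=0}^4s^{j+1}|\nabla^jA|\Big),$$
with $e(s)=0$ if the level set is empty. The maximum runs over all sheets.

Fix a smooth function $\varphi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $s\le1$, consider the variation $f_\tau=(1+\tau\varphi(\rho/s))f$. Put
$$P(s)=\frac d{d\tau}\Big|_{\tau=0}E\big(f_\tau|_{\{s<\rho<2s\}}\big),$$
where the domain is held fixed.

**Lemma 3 (total dilation flux).** *We have $|P(s)|\le C(s^2+\eta)$, with $C=C(M,h,\kappa,\Lambda)$.*

*Proof.* Since $\Sigma$ is closed and $f$ is critical, $-P(s)$ is the derivative of the energy of $(1+\tau)f$ on $\{\rho\le s\}$. That energy equals the energy of $f$ for the data (4), with $s$ replaced by $1+\tau$.

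The metric in (4) has derivative $q=x\cdot\partial h$. It satisfies $|q|\le C\rho^2$, $|\nabla q|\le C\rho$ and $|\nabla^2q|\le C$. So the derivative of $A$ is bounded by $C(\rho^2|A|+\rho)$, and the derivative of $\nabla A$ by $C(|\nabla A|+|A|^2+1)$.

Including the changes of the potential and of $\sigma$, the derivative of the energy density is bounded by
$$C(\rho^2|A|^2+1)+C\sigma^2(|\nabla A|^2+|A|^4).$$
Integrate over $\{\rho\le s\}$ and use (2) and (3). ∎

**Proposition 4.** *Let $\gamma=1/(2m_*)$. There are $\delta_0>0$ and $C$, depending only on $(M,h,\kappa,\Lambda)$, with the following property. Suppose that*
$$0<r<R,\qquad\sigma\le\delta_0r,\qquad\delta:=R+\sup_{[r,R]}e\le\delta_0 .$$
*Then for all $s\in[r,R]$,*
$$e(s)\le C\delta\big((s/R)^\gamma+(r/s)^\gamma\big)+C\sqrt\eta .$$

*Proof.* Suppose that $f_k$ is a counterexample for $\delta_0=1/k$ and $C=k$. Put
$$\vartheta_k(s)=\delta_k\big((s/R_k)^\gamma+(r_k/s)^\gamma\big)+\sqrt{\eta_k},\qquad\Gamma_k=\sup_{[r_k,R_k]}e_k/\vartheta_k>k .$$
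Choose $s_k$ with $\varepsilon_k:=e_k(s_k)\ge\frac12\Gamma_k\vartheta_k(s_k)$.

Since $\varepsilon_k\le\delta_k$, we have $\varepsilon_k\to0$, $r_k/s_k\to0$ and $s_k/R_k\to0$. Since $\delta_k\ge R_k$, we have $\vartheta_k(s)\ge s+\sqrt{\eta_k}$. Therefore
$$s_k^2+\eta_k=o(\varepsilon_k^2),\qquad\sigma_k/s_k\to0 .\tag{6}$$
By the choice of $s_k$, whenever $ts_k\in[r_k,R_k]$,
$$e_k(ts_k)\le2\varepsilon_k\max(t^\gamma,t^{-\gamma}).\tag{7}$$
View $f_k$ at scale $s_k$. On fixed annuli, Riemannian and Euclidean geometric quantities then differ by $O(s_k^2)=o(\varepsilon_k^2)$.

*Step 1: linearization.* By (3) and (7), $\int|A|^2\to0$ over every fixed annulus. Lemma 2 and (F2) give a smooth limit over $\mathbb R^n\setminus\{0\}$, with $A=0$ and $x^\perp=0$.

Each component of the limit is a proper local diffeomorphism onto a punctured plane through $0$. It is therefore the $m_i$-fold cover $\mathcal C_{m_i}$ of that punctured plane. By (3), $\sum m_i\le m_*$.

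Fix a component and a base point on it. Rotate coordinates so that the tangent plane of $f_k$ at the corresponding point is horizontal. Over compact sets exhausting $\mathcal C_{m_i}$, this sheet of $f_k$ is the graph of a function $u_{ik}$ that tends to $0$.

At the base point, $Du_{ik}=0$, and $|u_{ik}|=|f_k^\perp|=O(\varepsilon_k)$. By (7), the derivatives of $u_{ik}$ of orders $2$ to $6$ are locally $O(\varepsilon_k)$. So $u_{ik}=O(\varepsilon_k)$ in $C^6_{\rm loc}$. By Lemma 1, along a subsequence,
$$u_{ik}/\varepsilon_k\to u_i\ \text{ in }C^6_{\rm loc}(\mathcal C_{m_i}),\qquad\Delta^2u_i=0 .$$
Write $y=t(\cos\theta,\sin\theta)$ with $\theta\in\mathbb R/2\pi m_i\mathbb Z$. Locally uniformly,
$$\varepsilon_k^{-1}f_k^\perp\to u_i-t\partial_tu_i,\qquad\varepsilon_k^{-1}\nabla^jA\to D^{j+2}u_i\quad(j\le4).\tag{8}$$

*Step 2: only the rotating mode survives.* By (7) and (8),
$$|u_i-t\partial_tu_i|\le2t\max(t^\gamma,t^{-\gamma})\qquad(0<t<\infty).$$
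Expand $u_i$ in a Fourier series in $\theta$, with frequencies $\nu\in\frac1{m_i}\mathbb Z$. The coefficient of frequency $\nu$ solves an Euler equation with indicial roots $\pm\nu$ and $2\pm\nu$. It is a combination of the corresponding powers $t^a$, and of $t^a\log t$ for double roots.

If $a\ne1$, then $|a-1|\ge1/m_i>\gamma$, and $1-t\partial_t$ is injective on the span of $t^a$ and $t^a\log t$. So the bound excludes all such terms. The root $a=1$ occurs only for $\nu=\pm1$, where it is double. Hence
$$u_i(y)=B_iy\log t+B_i'y$$
for some linear maps $B_i,B_i':\mathbb R^2\to\mathbb R^{n-2}$.

*Step 3: the flux.* We claim that
$$\varepsilon_k^{-2}P_k(s_k)\to\pi\sum_im_i|B_i|^2 .\tag{9}$$
The sheets of Step 1 contain the whole preimage of $\{1\le|x|\le2\}$.

Put $\phi=\varphi(|f_k|)$. On each sheet, the vertical component of the variation $(1+\tau\phi)f_k$ is $(1+\tau\phi)u_{ik}$. This component and its $\tau$-derivative are $O(\varepsilon_k)$ in $C^3$. So $A$, $\nabla A$ and their $\tau$-derivatives are $O(\varepsilon_k)$.

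It follows that the regularizing term contributes $O(\varepsilon_k^2\sigma_k^2/s_k^2)$ to $P_k$. The potential and the ambient curvature contribute $O(s_k^2)$. Both are $o(\varepsilon_k^2)$ by (6), so only the Euclidean Willmore energy matters.

For a variation field $V$ in $\mathbb R^n$ and an orthonormal tangent frame $(\mathbf e_a)$, the derivative of $|H|^2d\mu$ is
$$\Big(\langle H,\Delta V\rangle-2\langle H,A_{ab}\rangle\langle\partial_aV,\mathbf e_b\rangle+|H|^2\langle\partial_aV,\mathbf e_a\rangle\Big)d\mu .$$
This follows by differentiating $2H=g^{ab}\nabla_a\nabla_bf$. For $V=\phi f$, the terms with no derivative of $\phi$ add up to $(2-4+2)\phi|H|^2=0$. What remains is
$$(\Delta\phi)\langle H,f^\perp\rangle-2\langle H,A(\nabla\phi,f^\top)\rangle+|H|^2\langle\nabla\phi,f^\top\rangle .\tag{10}$$

Put $b(\theta)=B_i(\cos\theta,\sin\theta)$. By (8) and Step 2,
$$\varepsilon_k^{-1}H\to b/t,\qquad\varepsilon_k^{-1}A(\partial_t,\partial_t)\to b/t,\qquad\varepsilon_k^{-1}f_k^\perp\to-tb .$$
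So (10), divided by $\varepsilon_k^2$, converges uniformly to $-|b|^2(\varphi''+2\varphi'/t)$. Finally,
$$-\int_1^2(t\varphi''+2\varphi')\,dt=1,\qquad\int_0^{2\pi m_i}|b|^2\,d\theta=\pi m_i|B_i|^2 .$$
This proves (9).

*Step 4: conclusion.* By Lemma 3 and (6), the left side of (9) tends to $0$. So every $B_i$ vanishes, and every $u_i$ is linear. Now (8) gives $e_k(s_k)=o(\varepsilon_k)$, contradicting the definition of $\varepsilon_k$. ∎

## 5. Proof of Theorem D

We pass to subsequences freely. Write $\eta_k=\eta(f_k)$, and let $\nu_k=(f_k)_*(|A|^2\mu)$, a measure on $M$ of mass at most $\Lambda$. We write $a_k\ll b_k$ for $a_k/b_k\to0$.

**Frames.** A *frame* is either $M$ itself, with scale $R_k=1$, or a sequence $(p_k,R_k)$ with $\sigma_k\ll R_k\ll1$. In the second case we view $f_k$ at scale $R_k$ about $p_k$.

In any frame, $\nu_k$ converges to a finite measure $\nu$. Let $Z$ be the finite set of atoms of $\nu$ of mass at least $\varepsilon_0$. By Lemma 2, (3) and (F2), the surfaces converge smoothly outside $Z$ to a proper immersion. By (4), this limit is critical for $W_\kappa$ in the frame $M$, and for $W$ in the other frames.

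**Resolving an atom.** Let $z\in Z$ have mass $\mathfrak m$, and let $z_k\in M$ be the points representing $z$. Choose $a\in(0,1)$ with
$$\nu\big(\overline B(z,4a)\setminus\{z\}\big)<\varepsilon_0/4 .$$
Consider closed balls with centre in $\overline B(z_k,aR_k)$ and $\nu_k$-mass at least $\mathfrak m-\varepsilon_0/2$. Let $\overline B(q_k,r_k)$ be one of smallest radius. Then $0<r_k\ll R_k$, and $q_k\to z$ in the frame. For large $k$,
$$\nu_k\big(B(q_k,3aR_k)\setminus\overline B(q_k,r_k)\big)<\varepsilon_0 .\tag{11}$$

Cauchy–Schwarz and (3) give $(\varepsilon_0/2)^2\le Cr_k^2\int|A|^4$. Hence $\sigma_k^2\le Cr_k^2\eta_k$, and $(q_k,r_k)$ is a frame. By the minimality of $r_k$, every atom in this new frame has mass at most $\mathfrak m-\varepsilon_0/2$.

Define $\rho$ and $e_k$ with centre $q_k$, and let $s\in[4r_k,aR_k]$. By (11) and Lemma 2, all derivatives of $A$ are bounded at scale $s$ on $\{2s/3<\rho<3s/2\}$. Interpolation on a graphical disc then shows that
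$$e_k(s)\ge\delta_0/2\quad\Longrightarrow\quad\int_{\{s/2<\rho<2s\}}\big(|A|^2+\rho^{-2}|\partial_\rho^\perp|^2\big)\,d\mu\ge c,$$
where $c>0$ does not depend on $k$ or $s$.

By (2) and (3), the set of such $s$ is covered by a bounded number of intervals $[s'/4,4s']$. Group together those intervals whose ratios stay bounded. We obtain scales
$$r_k=s_k^0\ll s_k^1\ll\dots\ll s_k^{I+1}=R_k$$
and a constant $T_0$ such that Proposition 4 applies on each interval $[T_0s_k^i,s_k^{i+1}/T_0]$. On that interval,
$$e_k(s)\le C\big(w(s)+\sqrt{\eta_k}\big),\qquad w(s):=(s/s_k^{i+1})^\gamma+(s_k^i/s)^\gamma .\tag{12}$$

Keep the intermediate frames $(q_k,s_k^i)$, $1\le i\le I$, and assign them $Z=\{0\}$. By (11), convergence in these frames is smooth outside $0$. In the frame $(q_k,r_k)$, repeat the construction at every point of its set $Z$.

We start this process from the frame $M$. The masses of atoms drop by $\varepsilon_0/2$ in each generation, so it ends with finitely many frames.

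**The energy identity.** Take $T_0$ large enough for all the frames. For $T\ge T_0$, let $\mathcal N_k(T)\subset\Sigma$ be the union of all the regions
$$\{Ts_k^i<\rho<s_k^{i+1}/T\}.$$
The function $\rho$ has no critical point in these regions, so they are unions of annuli.

The complement $\mathcal B_k(T)$ is a disjoint union of *bodies*, one for each frame. Each body converges smoothly in its frame to a compact part of the limit. These compact parts exhaust the limits as $T\to\infty$.

Now sum (12) over dyadic shells, using (3). If $\sigma_k>0$, there are at most $C\log(1/\sigma_k)$ shells. We get
$$\int_{\mathcal N_k(T)}|A|^2\,d\mu\le CT^{-2\gamma}+C\eta_k\log(1/\sigma_k).$$
Also, the area outside the body of the frame $M$ is at most $CT^{-2}$. Let $k\to\infty$ and then $T\to\infty$. By (1), this proves (c).

**The punctures.** Passing to the limit in (12) gives $e(s)\le Cs^\gamma$ near each point of $Z$. In a Euclidean frame it also gives $e(s)\le Cs^{-\gamma}$ near infinity.

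By properness, each limit surface therefore consists of a compact part and finitely many half-open annuli. There is one such annulus for each boundary circle of its body. This proves (b).

By (3), $\log\rho$ has uniformly bounded Dirichlet energy on dyadic shells. So each half-open annulus has infinite modulus, and is conformally a punctured disc. Over points of $Z$, (F4) gives the required extension.

For the ends, move the origin off the closure of the surface and invert. The inverted surface satisfies
$$d\hat\mu=|x|^{-4}d\mu,\qquad|\hat A|^2d\hat\mu\le C\big(|A|^2+|x|^{-4}|x^\perp|^2\big)d\mu .$$
Both are integrable by (2) and (3), so (F4) applies again. This proves Theorem D. ∎

**Two consequences.** First, $|\hat H|^2d\hat\mu=(|H|^2+2\Delta\log|x|)\,d\mu$. The flux of $\log|x|$ is $2\pi m$ at an end of multiplicity $m$, and $0$ at the other punctures. Hence $W(\omega_j)=W(\hat\omega_j)-4\pi\theta_j$.

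Second, suppose that $\sigma_k=0$. In normal coordinates, (12) bounds the derivative of the tangent plane by $Cw(\rho)/\rho$. The level curves $\{\rho=s\}$ in the necks have length at most $Cs$. So the tangent plane oscillates by at most $CT^{-\gamma}$ on each annulus of $\mathcal N_k(T)$.

## 6. The area bound and Theorem A

The next statement is a conformal analogue, for critical points, of the area bound of Bangert and Kuwert [BK].

**Proposition 5.** *Assume (G). Critical immersions of $\Sigma$ with bounded $W_\kappa$ have bounded area, uniformly in $\sigma$ and $\lambda$.*

*Proof.* Suppose that the areas $\mathfrak a_k$ tend to infinity. Since $W_{\sec}=\frac12\int|A^\circ|^2+2\pi\chi(\Sigma)$, we have
$$\int_\Sigma\big(|K|+|A|^2+\mathfrak a_k|A^\circ|^2\big)\,d\mu\le C\mathfrak a_k .\tag{13}$$

If $I$ intrinsic balls of radius $R$ cover a closed surface, then
$$\operatorname{Area}\le\pi R^2I+\tfrac12R^2\int|K|\,d\mu .\tag{14}$$
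To see this, use polar coordinates $dt^2+\mathcal J^2d\theta^2$ on the Voronoi cell of each centre. Up to a null set, the cell is $\{t<t(\theta)\}$ with $t(\theta)\le R$. The Jacobi equation gives $\partial_t\mathcal J\le1+\int_0^{t(\theta)}|K|\mathcal J\,dt$. Integrate twice in $t$, then in $\theta$, and sum over the cells.

Fix a small $r>0$. Suppose that every intrinsic ball of radius $r$ has
$$\int\big(|A|^2+\mathfrak a_k|A^\circ|^2\big)\,d\mu>\varepsilon_0 .$$
By (13), a maximal disjoint family of such balls has at most $C\mathfrak a_k$ members. The doubled balls cover $\Sigma$, so (14) gives $\mathfrak a_k\le Cr^2\mathfrak a_k$. This is false for a small $r$ independent of $k$.

So some ball of radius $r$ has $\int|A|^2\le\varepsilon_0$ and $\int|A^\circ|^2\le\varepsilon_0/\mathfrak a_k$. By Lemma 2, smaller concentric discs subconverge smoothly to a totally umbilic disc. This contradicts (G). ∎

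**Condition (G) is generic.** Fix the $(j+2)$-jet of a surface at a point. The tensor $A$ can be changed arbitrarily by changing the first normal derivatives of $h$ along the surface. So the vanishing of the $j$-jet of $A^\circ$ imposes $2(n-2)\binom{j+2}2$ independent conditions on the $(j+1)$-jet of $h$.

The $(j+2)$-jets of surfaces through the point depend on fewer than $(n-2)\binom{j+4}2$ parameters. For large $j$, the jets of metrics that admit such an umbilic jet thus form a semialgebraic set of codimension greater than $n$. By Thom's jet transversality theorem, a residual set of metrics avoids this set.

**Proof of Theorem A.** In case (P), the energy bounds the area. In case (G), use Proposition 5. In case (E), dilate to unit area. By (F1), the surfaces then lie in a fixed ball after translation, and we regard this ball as part of a flat torus.

Now apply Theorem D with $\sigma_k=\lambda_k=0$. The statement on tangent planes was proved at the end of Section 5. ∎

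## 7. Proof of Theorem B

We use Struwe's monotonicity trick [St]. Its use to obtain a logarithmic entropy condition follows Lamm [Lam] and Rivière [Ri]. Put
$$\mathcal R(f)=\int_\Sigma\big(1+|\nabla A|^2+|A|^4\big)\,d\mu,\qquad E_\tau=W_\kappa+\tau\mathcal R\quad(0<\tau\le1).$$
Critical points of $E_\tau$ are $(\sqrt\tau,\tau)$-critical.

Let $\Pi$ be the nearest-point projection onto $M\subset\mathbb R^N$. In case (E) it is the identity. For smooth $V:\Sigma\to\mathbb R^N$, define, using the metric induced by $f$,
$$\|V\|_f=\|V\|_\infty+\|\nabla V\|_\infty+\|\nabla^2V\|_{L^4}+\|\nabla^3V\|_{L^2}.$$
Put $dE_\tau(f)V=\frac d{dt}\big|_{t=0}E_\tau(\Pi(f+tV))$, and let $\|dE_\tau(f)\|$ be the dual norm.

**Lemma 6.** *Fix $\tau$ and $K_0$.*

*(i) There are $t_0,C>0$ with the following property. If $\mathcal R(f)\le K_0$, $\|V\|_f\le1$ and $0\le t\le t_0$, then $\Pi(f+tV)$ is an immersion, and*
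$$E_\tau(\Pi(f+tV))\le E_\tau(f)+t\,dE_\tau(f)V+Ct^2 .$$

*(ii) Suppose that $\mathcal R(f_j)\le K_0$ and $\|dE_\tau(f_j)\|\to0$. Then $E_\tau$ has a smooth critical point $f$, regularly homotopic to some $f_j$, such that along a subsequence $W_\kappa(f_j)\to W_\kappa(f)$ and $\mathcal R(f_j)\to\mathcal R(f)$.*

*Proof.* (i) Put $f_t=\Pi(f+tV)$. Since $|V|,|\nabla V|\le1$, its induced metric is uniformly equivalent to that of $f$ for small $t$.

Use the connection and area form of $f$. The energy density of $f_t$ is then a polynomial in $\nabla^2f_t$ and $\nabla^3f_t$, with coefficients smooth in $(f_t,\nabla f_t)$. Its degree is at most $4$ when these two variables have weights $1$ and $2$. So its second $t$-derivative is bounded by
$$C\big(1+|\nabla^2f|^4+|\nabla^3f|^2+|\nabla^2V|^4+|\nabla^3V|^2\big).$$
This has bounded integral, because $|\nabla^2f|\le C(1+|A|)$ and $|\nabla^3f|\le C(1+|A|^2+|\nabla A|)$.

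(ii) By (F3), after reparametrization, and translation in case (E), the $f_j$ subconverge in $C^1$ to an immersion $f$. Locally, in a fixed chart of $M$, the surfaces are graphs of smooth functions $u_j$ over a fixed disc, with $u_j\to u$ in $C^1$. The bound on $\mathcal R$ bounds $u_j$ in $W^{3,2}$. Hence $D^2u_j\to D^2u$ in every $L^q$, $q<\infty$.

The Lagrangian of a graph has the form
$$a[D^3u,D^3u]+b\cdot D^3u+c .$$
Here $a=a(y,u,Du)$ is positive definite. The terms $b$ and $c$ are polynomials in $D^2u$ of degrees at most $2$ and $4$, with coefficients smooth in $(y,u,Du)$. The first variation in a compactly supported direction $\xi$ is
$$\int(2aD^3u+b)\cdot D^3\xi+\ell_2\cdot D^2\xi+\ell_1\cdot D\xi+\ell_0\cdot\xi ,\tag{15}$$
where
$$|\ell_2|\le C(1+|D^2u|)(1+|D^2u|^2+|D^3u|),\qquad|\ell_1|+|\ell_0|\le C(1+|D^2u|^4+|D^3u|^2).$$
The field $V$ corresponding to $\xi$ satisfies $\|V\|_{f_j}\le C\|\xi\|_{W^{3,2}}$. So at $u_j$, the expression (15) is $o(1)\|\xi\|_{W^{3,2}}$.

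Take $\xi=\zeta(u_j-u)$ with a cutoff $\zeta\geq0$. This tends to zero in $C^1$, in every $W^{2,q}$, and weakly in $W^{3,2}$. Along the sequence, $b$ converges in $L^2$, $\ell_2$ is bounded in $L^{3/2}$, and $\ell_0,\ell_1$ are bounded in $L^1$. It follows that
$$\int\zeta\,a(y,u_j,Du_j)\big[D^3(u_j-u),D^3(u_j-u)\big]\to0 .$$
So $u_j\to u$ in $W^{3,2}_{\rm loc}$. Hence the energies converge, and $u$ is a weak solution.

For regularity, read (15) as a linear strongly elliptic system with Hölder continuous leading coefficient $a$. We have $b\in L^q$ for all $q<\infty$, $\ell_2\in L^p$ for all $p<2$, and $\ell_0,\ell_1\in L^1$. In dimension two, the right side therefore lies in $W^{-3,q}$ for all $q<\infty$.

The $L^q$ theory gives $u\in W^{3,q}_{\rm loc}$ for all $q<\infty$. Schauder theory in divergence form then gives $u\in C^{3,\alpha}$. If $u\in C^{l,\alpha}$ with $l\ge3$, then $a,b\in C^{l-2,\alpha}$ and $\ell_i\in C^{l-3,\alpha}$, so $u\in C^{l+1,\alpha}$. Thus $u$ is smooth.

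The graph charts define a smooth structure in which $f$ is smooth. By uniqueness of smooth structures on surfaces, $f$ is smooth after a $C^1$ reparametrization. It is $C^1$-close to a reparametrization of some $f_j$. After one more reparametrization, it is therefore regularly homotopic to that $f_j$. ∎

Let $\beta(\tau)=\inf_{\Phi\in\mathcal F}\max_XE_\tau\circ\Phi$. In all three settings $W_\kappa$ is bounded below, so $\beta$ is finite. The function $\beta(\tau)$ is nondecreasing. It tends to $\beta$ as $\tau\to0$, because $\mathcal R$ is bounded on each compact family.

**Lemma 7.** *If $\tau$ is small and $\beta'(\tau)$ exists, then $E_\tau$ has a smooth critical point $f$ with $E_\tau(f)=\beta(\tau)$ and $\mathcal R(f)\le\beta'(\tau)$. It is regularly homotopic to a member of $\Phi_0(X)$.*

*Proof.* Choose $\Phi_j\in\mathcal F$ with $\max E_{\tau+1/j}\circ\Phi_j\le\beta(\tau+1/j)+j^{-2}$. Then $\max E_\tau\circ\Phi_j\to\beta(\tau)$. Put
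$$X_j=\{x\in X:E_\tau(\Phi_j(x))\ge\beta(\tau)-j^{-2}\}.$$
For small $\tau$ and large $j$, this set is disjoint from $X_0$. On $X_j$,
$$\mathcal R\circ\Phi_j\le j\big(\beta(\tau+1/j)-\beta(\tau)\big)+2/j=\beta'(\tau)+o(1).$$
By Lemma 6(ii), it suffices to show that $\inf_{X_j}\|dE_\tau(\Phi_j(x))\|\to0$.

Suppose instead that this infimum exceeds $2\delta>0$ along a subsequence. A partition of unity gives smooth fields $V_x$, continuous in $x\in X_j$, with
$$\|V_x\|_{\Phi_j(x)}\le1,\qquad dE_\tau(\Phi_j(x))V_x\le-\delta .$$
Let $\zeta:X\to[0,1]$ be continuous, equal to $0$ off $X_j$, and equal to $1$ where $E_\tau\circ\Phi_j\ge\beta(\tau)$.

Take $t=\min(t_0,\delta/(2C))$, with the constants of Lemma 6(i). This number does not depend on $j$. The family $x\mapsto\Pi(\Phi_j(x)+t\zeta(x)V_x)$ belongs to $\mathcal F$. Its energy at $x$ is at most $E_\tau(\Phi_j(x))-t\zeta(x)\delta/2$. For large $j$, its maximum is therefore less than $\beta(\tau)$, a contradiction. ∎

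**Conclusion of the proof.** The function $\beta'$ is integrable near $0$, while $1/(\tau\log(1/\tau))$ is not. So there are points of differentiability $\tau_k\to0$ with $\tau_k\log(1/\tau_k)\beta'(\tau_k)\to0$. Lemma 7 gives critical points $f_k$ with
$$W_\kappa(f_k)\to\beta,\qquad\tau_k\log(1/\tau_k)\,\mathcal R(f_k)\to0 .\tag{16}$$
In case (P) their areas are bounded by the energy, and in case (G) by Proposition 5. So Theorem D applies.

In case (E), let $\mathfrak a_k=\operatorname{Area}(f_k)$. Criticality under dilations gives $\int(|\nabla A|^2+|A|^4)=\mathfrak a_k$. By Willmore's inequality $W\geq4\pi$ and Cauchy–Schwarz, $8\pi\le\int|A|^2\le\mathfrak a_k$. By (16), $\tau_k\mathfrak a_k\to0$.

The unit-area immersions $\mathfrak a_k^{-1/2}f_k$ are thus $(\sigma_k,\lambda_k)$-critical, where for large $k$
$$\sigma_k^2=\tau_k/\mathfrak a_k\in[\tau_k^2,\tau_k],\qquad\lambda_k=\eta_k=\tau_k\mathfrak a_k .$$
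So (16) implies (1). Place the surfaces in a flat torus as before, and apply Theorem D.

Finally, if $\omega_0$ is empty, then the areas tend to zero. By (F1) so do the diameters, and $f_k$ is null-homotopic for large $k$. ∎

## 8. Proof of Theorem C

We use weighted inequalities on the necks, an idea from [DGR, MR]. As in the proof of Theorem A, we may assume that $M$ is closed and the areas are bounded.

Suppose that the theorem fails. Then there are Willmore immersions $f_k$ whose second variations $Q_k$ are nonpositive on spaces $\mathcal V_k$ of smooth normal fields, with $\dim\mathcal V_k\to\infty$. Apply Section 5 with $\sigma_k=\lambda_k=0$.

On $\mathcal N_k(T_0)$, put $\varrho=\rho$ and let $w=w(\rho)$ be the weight in (12). On each body of $\mathcal B_k(T_0)$, let $\varrho$ be the scale of its frame and put $w=1$. Then, everywhere on $\Sigma$,
$$\varrho+\sum_{j=0}^2\varrho^{j+1}|\nabla^jA|\le Cw .\tag{17}$$
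For a normal field $V$, write $|V|_*=\varrho^{-1}|\nabla V|+\varrho^{-2}|V|$.

The second variation density along $\exp(tV)$ is a quadratic form in $(V,\nabla V,\nabla^2V)$. Its part quadratic in $\nabla^2V$ is $\frac12|\Delta V|^2$. Its other coefficients vanish for a Euclidean plane with $\kappa=0$. By (17), they are $O(w)$ at scale $\varrho$. So the remaining terms are bounded by
$$Cw\,(|\nabla^2V|+|V|_*)\,|V|_* .$$
Integrating by parts replaces $\int|\Delta V|^2$ by $\int|\nabla^2V|^2$. The errors have the same form, because the tangent and normal curvatures are $O(w\varrho^{-2})$. Hence
$$Q_k(V)\ge\tfrac14\int_\Sigma|\nabla^2V|^2-C\int_\Sigma w|V|_*^2 .\tag{18}$$

On $\mathcal N_k(T)$, (12) gives $|\nabla\rho|^2=1+O(T^{-\gamma})$ and $\Delta\rho^2=4+O(T^{-\gamma})$. Therefore
$$\operatorname{div}(\rho^{\alpha-1}\nabla\rho)=\big(\alpha+O(T^{-\gamma})\big)\rho^{\alpha-2}.$$
Fix $\alpha\ne0$ and take $T$ large. Multiply by $\psi^2$, where $\psi$ is Lipschitz with compact support in $\mathcal N_k(T)$. Integrating by parts gives Hardy's inequality
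$$\int\rho^{\alpha-2}\psi^2\le C_\alpha\int\rho^\alpha|\nabla\psi|^2 .$$
Apply it with $\alpha=\pm\gamma-2$ and $\psi=|V|$, and then with $\alpha=\pm\gamma$ and $\psi=|\nabla V|$. For $V$ supported in $\mathcal N_k(T)$, we obtain
$$\int w|V|_*^2\le C\int w|\nabla^2V|^2\le CT^{-\gamma}\int|\nabla^2V|^2 .$$

For general $V$, apply this to $\zeta V$, where $\zeta$ is a radial cutoff supported in $\mathcal N_k(T)$ and equal to $1$ on $\mathcal N_k(2T)$. Fix $T$ large. Then (18) becomes
$$Q_k(V)\ge\tfrac18\int_\Sigma|\nabla^2V|^2-C\int_{\mathcal B_k(2T)}|V|_*^2 .\tag{19}$$

Since $\dim\mathcal V_k\to\infty$, we can choose nonzero $V_k\in\mathcal V_k$ vanishing on finite sets that become dense in each rescaled body of $\mathcal B_k(2T)$. The last integral in (19) is nonzero for $V_k$. Otherwise $V_k$ would vanish on the bodies and have $\nabla^2V_k=0$, which forces $V_k=0$. Normalize this integral to be $1$.

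By (19), the rescaled fields are bounded in $W^{2,2}$ on the bodies, which converge smoothly. So they subconverge in $W^{1,2}\cap C^0$. The limits vanish, because the zeros become dense. This contradicts the normalization. ∎
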